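# The denominator in the basis problem for Siegel modular forms.

Claude

*Autonomous unpublished manuscript*

The basis problem asks which modular forms are linear combinations of theta series. For the full Siegel modular group of degree $n$ and a weight $k>2n$ divisible by 4, Böcherer [Bö1] proved in 1983 that the theta series of the even unimodular lattices of rank $2k$ span all forms over $\mathbf C$. His proof divides by values of $L$-functions and leaves open what happens over $\mathbf Z$ or modulo a prime. Denominators do occur. Borcherds [Bor] found a congruence modulo 24 in degree 1, and the cusp form of degree 12 and weight 12 of Borcherds, Freitag and Weissauer [BFW] has denominators of up to 19 digits when written in terms of theta series. The integral basis theorems that we know of concern elliptic modular forms (Emerton [E], Hida [Hi]).

In this paper we find the denominator in every degree. Let $M_k$ be the group of Siegel modular forms of degree $n$ and weight $k$ with integral Fourier coefficients, and let $\Theta_k$ be the subgroup generated by the theta series of even unimodular lattices. Let
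$$\nu_n=\prod_p p^{\,\sum_{i\ge0}\lfloor 2n/(p^i(p-1))\rfloor}=24,\ 5760,\ 2903040,\ \dots$$
be Minkowski's bound for the orders of finite subgroups of $\mathrm{GL}(2n,\mathbf Q)$. We prove that
$$\nu_nM_k\subset\Theta_k\subset M_k$$
for all sufficiently large $k$ divisible by 4, and that for infinitely many $k$ no smaller number will do (theorems 8 and 10). So in large weight the basis problem has a positive answer modulo $p$ exactly when $p>2n+1$. The proof is geometric, and it gives no explicit bound for $k$.

We also determine the linear relations between the theta series. These were studied in rank 24 in [BFW] and [CL], and Müller [Mü] has bounded the degree in which they disappear. We show that in rank at least $3n+2$ the construction of [BFW] with the Dickson invariant produces all of them (theorem 13). This last result, unlike the others, uses Arthur's classification.

## Theta series with characteristics.

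Lattices are even, and they are positive definite unless we say otherwise. Weights are divisible by 4. We put $Q(x)=\frac12(x,x)$ and $e(t)=\exp(2\pi it)$. For tuples $x,y$ of vectors we write $T(x)$ for the Gram matrix of $x$, and $x\cdot y=\sum(x_i,y_i)$. The theta series of $L$ is $\theta_L(Z)=\sum_{x\in L^n}e(\frac12\operatorname{tr}T(x)Z)$.

Up to theorem 7 we fix a prime $p$ and an odd prime $\ell\ne p$. The letter $N$ denotes a power of $\ell$ with $N\ge\ell$. Let $\kappa=\overline{\mathbf F}_p$ and let $O$ be its ring of Witt vectors, which we embed in $\mathbf C$. It contains all roots of unity of $\ell$-power order. Let $e_\ell$ be the character of $\mathbf Q_\ell$ which agrees with $e$ on $\mathbf Z[1/\ell]$. The group $K=\mathrm{Sp}(2n,\mathbf Z_\ell)$ acts from the right on the module $W=W_n=\mathbf Z_\ell^{2n}$ of rows $w=(w',w'')$. We denote by $\mathcal M_N$ the graded ring of modular forms of principal level $N$ with Fourier coefficients in $O$, and by $\mathcal M_\infty$ the union of these rings. The slash action extends to an action of $K$ on $\mathcal M_\infty$.

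Let $L$ be unimodular of rank $2k$ and put $V=L\otimes\mathbf Q_\ell$. For a locally constant function $\varphi:V^n\to O$ with compact support we form
$$\sum_{x\in L[1/\ell]^n}\varphi(x)\,e(\tfrac12\operatorname{tr}T(x)Z).$$
Let $\mathcal R_\infty$ be the $O$-module spanned by these series, for all $L$ and $\varphi$. It is a graded ring.

The lattice $L\otimes\mathbf Z_\ell$ is a sum of $k$ hyperbolic planes. So we may write $x\in V^n$ as a pair $(u,v)$ of $k\times n$ matrices with $T(x)=u^tv+v^tu$. The partial Fourier transform
$$\varphi(u,v)=\int\psi(u,y)\,e_\ell(\operatorname{tr}v^ty)\,dy$$
is a bijection between the functions $\varphi$ and the functions $\psi$ of the same kind on $k\times2n$ matrices $w=(u,y)$. We denote the corresponding series by $\theta(\psi)$. Then
$$\theta(\psi)|\gamma=\theta(\psi^\gamma),\qquad\psi^\gamma(w)=\psi(w\gamma^{-1}).\tag1$$
This is immediate for translations and is the Poisson formula for $Z\mapsto-Z^{-1}$. Hence it holds on $\mathrm{Sp}(2n,\mathbf Z)$, and by continuity on $K$. In particular $\mathcal R_\infty$ is a $K$-stable subring of $\mathcal M_\infty$. The matrix $\mathrm{diag}(A,A^{-t})$ replaces $\varphi(x)$ by $\varphi(xA^{-1})$, and the translation by $S$ multiplies $\varphi(x)$ by $e_\ell(\frac12\operatorname{tr}T(x)S)$.

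The first lemma is an integral form of a theorem of Howe on the Weil representation (see [MVW], chapter 5). Its analogue for codes is in [NRS].

**Lemma 1.** *If $\psi$ is $K$-invariant, then $\theta(\psi)\in O\Theta_k$.*

*Proof.* For a $\mathbf Z_\ell$-lattice $U\subset\mathbf Q_\ell^k$ and a skew-symmetric $k\times k$ matrix $b$ we put
$$\psi_{U,b}(w)=e_\ell\bigl(\tfrac12\operatorname{tr}b(uy^t-yu^t)\bigr)\quad\text{if }Uw\subset W,$$
and $\psi_{U,b}(w)=0$ otherwise. The corresponding $\varphi$ is a power of $\ell$ times the characteristic function of $L_1^n$, where $L_1=\{(u,v):u\in U^\vee,\ v+bu\in U\}$. This $\mathbf Z_\ell$-lattice is self-dual. So $L[1/\ell]\cap L_1$ is even unimodular, and $\theta(\psi_{U,b})\in O\Theta_k$. It remains to show that the $\psi_{U,b}$ span the invariant functions.

They separate the $K$-orbits. Suppose that they all agree at $w_1$ and $w_2$. Then the rows of $w_1$ and of $w_2$ have the same symplectic Gram matrix, and the module $\{t\in\mathbf Q_\ell^k:tw_i\in W\}$ is the same for $i=1,2$. Its largest divisible submodule is the kernel of $w_i$. So $tw_1\mapsto tw_2$ is an isometry between two direct summands of $W$. By Witt's theorem, which lifts from $\mathbf F_\ell$ to $\mathbf Z_\ell$ by Hensel's lemma, it extends to an element of $K$.

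Their span is closed under products, because $\psi_{U,b}\psi_{U',b'}=\psi_{U+U',b+b'}$. Choose $U_0$ such that the compact set $C=\{w:U_0w\subset W\}$ contains the support of $\psi$. The characteristic function of $C$ is $\psi_{U_0,0}$. Each $\psi_{U,b}$ with $U\supset U_0$ takes finitely many values, and their differences are units of $O$. By interpolation the span contains the characteristic functions of its level sets in $C$. These sets separate the orbits. So by compactness every $K$-stable open and closed subset of $C$ is a Boolean combination of them, and lemma 1 follows.

For $a=(a',a'')\in V^n\times V^n=V\otimes W$ we define
$$\theta_L[a](Z,z)=\sum_x e_\ell\bigl((x-\tfrac12a')\cdot a''\bigr)\,e\bigl(\tfrac12\operatorname{tr}T(x)Z+x\cdot z\bigr),$$
where $x$ runs over the elements of $L[1/\ell]^n$ congruent to $a'$ modulo $(L\otimes\mathbf Z_\ell)^n$. This is locally constant in $a$. Its value at $z=0$ is an element $\theta_L[a]$ of $\mathcal R_\infty$. The normalization is such that the classical transformation formula reads
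$$\theta_L[a]\,|\,\gamma=\theta_L[a\gamma]\qquad(\gamma\in K).\tag2$$

## Theta constants determine an abelian variety.

In this section we work in an arbitrary degree $g\ge0$. Let $A_{g,N}$ be the moduli scheme over $O$ of principally polarized abelian schemes of dimension $g$ with symplectic level $N$ structure. It is smooth with geometrically irreducible fibres. We denote its Hodge line bundle by $\omega$.

Let $(B,\lambda)$ be a principally polarized abelian scheme and $J$ a lattice, possibly semidefinite. Write $Q(x)=\beta(x,x)$ with an integral bilinear form $\beta$, and pull back the Poincaré bundle of $B\otimes J$ along $(1,\lambda\otimes\beta)$. This gives a symmetric rigidified line bundle $\mathcal L_J$ on $B\otimes J$. It is compatible with isometries and orthogonal sums, and it is ample if $J$ is definite. The sections of $\mathcal L_J\otimes\omega^k$ for the universal $B$ are the Jacobi forms of weight $k$ and index $J$. By the $q$-expansion principle, a modular form or Jacobi form with Fourier coefficients in $O$ is a section over $O$ ([FC], chapter V, and [Kr]).

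If $L$ is unimodular, the direct image of $\mathcal L_L\otimes\omega^k$ is a line bundle on $A_{g,N}$, and $\theta_L[0](Z,z)$ is a section of it. This section has no zero in characteristic 0 and does not vanish identically modulo $p$. So it has no zero at all.

A characteristic $a$ defines the torsion point $\bar a=a'Z+a''$ of $B\otimes L$. For $a\in2L[1/\ell]^{2g}$ we have
$$\theta_L[a](Z,z)=e\bigl(\tfrac12\operatorname{tr}T(a')Z+a'\cdot z+\tfrac12a'\cdot a''\bigr)\,\theta_L[0](Z,z+\bar a).$$
If $Na$ is integral, the exponential factor at $z=0$ is a trivialization of $\bar a^*\mathcal L_L$ at level $N^2$. Its $N^2$-th power is the canonical trivialization given by $[N]^*\mathcal L_L\cong\mathcal L_L^{N^2}$. The $N^2$-th roots of the latter form a finite étale covering of $A_{g,N^2}$, and $O$ is strictly henselian. Hence our trivialization is defined over $O$. This is Mumford's algebraic theta function ([M2], §5). The same trivializations exist for lattices which are not unimodular.

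Now let $J\subset L$ be a primitive sublattice and let $a\in(J^\perp\otimes\mathbf Q_\ell)\otimes W_g$. Restricting $\theta_L[a](Z,z)$ to $z\in J\otimes\mathbf C^g$ gives a Jacobi form $s_a$ of index $J$. By the formula above it is the restriction of $\theta_L[0](Z,z)$ to $\bar a+B\otimes J$. Its value at $\bar c$, for $c\in(J\otimes\mathbf Q_\ell)\otimes W_g$, is $\theta_L[a+c]$.

Let $S$ be a local Artinian $O$-algebra with residue field $\kappa$. A *test object* over $S$ is a triple $\xi=(B,\alpha,\eta)$. Here $B$ is a principally polarized abelian scheme, $\alpha:W_g\to T_\ell B$ is a symplectic isomorphism, and $\eta$ is a generator of $\omega_B^4$. At $\xi$ a modular form of $\ell$-power level has a value in $S$, and a Jacobi form of index $J$ has a value in $H^0(B\otimes J,\mathcal L_J)$.

**Lemma 2.** *The sections $s_a(\xi)$ generate the $S$-module $H^0(B\otimes J,\mathcal L_J)$.*

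*Proof.* By Nakayama's lemma we may take $S=\kappa$. Pull back $\theta_L[0]$ along the isogeny $\mu:(B\otimes J)\times(B\otimes J^\perp)\to B\otimes L$. We get a nonzero element $t$ of $H^0(\mathcal L_J)\otimes H^0(\mathcal L_{J^\perp})$, and $s_a=t(\cdot,\bar a)$. The points $\bar a$ are Zariski dense in $B\otimes J^\perp$. So the span $E$ of the $s_a$ is the smallest subspace with $t\in E\otimes H^0(\mathcal L_{J^\perp})$.

As $J$ is primitive and $L$ is unimodular, $L/(J\oplus J^\perp)\cong J^\vee/J$. Hence the group scheme $\ker\mu$ projects isomorphically onto the kernel of the polarization $B\otimes J\to B\otimes J^\vee$. The section $t$ is fixed by the lift of $\ker\mu$ to the theta group of $\mu^*\mathcal L_L$. Therefore $E$ is stable under the theta group scheme of $\mathcal L_J$. By Mumford's structure theorem, $H^0(\mathcal L_J)$ is an irreducible module for this group scheme, even if $p$ divides $\det J$ ([S], §0). So $E=H^0(\mathcal L_J)$, as claimed.

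Fix $v\in E_8$ with $(v,v)=4$. For $J=\mathbf Zv$ we have $B\otimes J=B$, and $\mathcal L_J$ is very ample because it belongs to four times the polarization. Lemma 2 shows in particular:

(3) For every $c\in W_g\otimes\mathbf Q_\ell$ there is an $a$ orthogonal to $v$ such that $\theta_{E_8}[a+v\otimes c](\xi)$ is a unit.

For a test object over $\kappa$ we denote by $S_j$ the universal deformation ring of $(B,\eta)$ over $O$, modulo the $j$-th power of its maximal ideal. We denote by $B_j$ the deformation over $S_j$. The level structure extends uniquely to $B_j$. The next lemma is a variant of Mumford's embedding theorem [M1].

**Lemma 3.** *Two test objects of dimension $g$ over $S$ at which all $\theta_{E_8}[a]$ have the same values are isomorphic. The values of the $\theta_{E_8}[a]$ at the universal deformation generate $S_j$ as an $O$-algebra.*

*Proof.* Take $J=\mathbf Zv$. Choose finitely many $s_a$ which generate the sections for both objects. They embed both abelian schemes in one projective space over $S$. The torsion point given by $c$ has the coordinates $\theta_{E_8}[a+v\otimes c]$, so it has the same image under both embeddings. The torsion points of $\ell$-power order are schematically dense in an abelian scheme over $S$. So the two images coincide.

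The resulting isomorphism respects $\alpha$. Hence it preserves the origin, the group law, the Weil pairing and the polarization. It preserves $\eta$ because some $\theta_{E_8}[a]$, which has weight 4, is a unit.

Suppose that the values did not generate $S_j$. Then there would be a nontrivial deformation over $\kappa[\varepsilon]$ with the same values as the trivial one. By the first part the two are isomorphic. The isomorphism respects $\alpha$, so it is the identity modulo $\varepsilon$. This contradiction finishes the proof.

## Approximation of modular forms by theta series.

We return to degree $n$. Let $\xi$ be a test object over $\kappa$ of dimension $g\le n$, and put $r=n-g$. Write $Z=\begin{pmatrix}\tau&z\\z^t&\rho\end{pmatrix}$ with $\tau$ of size $g$. A form $f\in\mathcal M_N$ has a Fourier–Jacobi expansion
$$f=\sum_{T\ge0}f_T(\tau,z)\,q^T,\qquad q^T=e(\tfrac12\operatorname{tr}T\rho),$$
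in which $f_T(\tau,Nz)$ is a Jacobi form of index $N^2T$. We evaluate the coefficients at the deformation over $S_j$ and discard the terms with $\operatorname{tr}T>j$. This defines a ring homomorphism
$$\mathrm{ev}=\mathrm{ev}_{\xi,j}:\mathcal M_\infty\longrightarrow\mathcal F_j(\xi).$$
Here $\mathcal F_j(\xi)$ is the ring of finite truncated series whose coefficient of $q^T$ lies in $\varinjlim_NH^0(B_j^r,\mathcal L_{N^2T})$. It is a local ring with residue field $\kappa$, and every element of its maximal ideal is nilpotent. The residue of $\mathrm{ev}(f)$ is $\chi_\xi(f):=f_0(\xi)$.

We need the following facts ([FC], V.2.5 and V.2.7; see also [L], 7.2). The $O$-algebra $\mathcal M_N$ is finitely generated. Its Proj is the minimal compactification of $A_{n,N}$, on which $\omega$ is an ample line bundle. The strata are the $K$-translates of the $A_{g,N}$ with $g\le n$. The Fourier–Jacobi expansion is injective on the completed local rings.

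Thus every closed point $y$ of $\operatorname{Spec}(\mathcal M_N/p)$ other than the vertex has the form $f\mapsto\chi_\xi(f|\gamma)$ with $\gamma\in K$. In a complete Noetherian local ring, a decreasing sequence of ideals with zero intersection tends to zero (Chevalley's lemma). This gives:

(4) For each $i$ there is a $j$ such that $f\in\mathcal M_N$ and $\mathrm{ev}_{\xi,j}(f|\gamma)=0$ imply $f\in\mathfrak m_y^i$.

Let $Y_g\subset W$ be the summand defined by $w'_{g+1}=\dots=w'_n=0$, so that $Y_g/Y_g^\perp=W_g$. The stabilizer of $Y_g$ in $K$ is $P\rtimes\mathrm{Sp}(2g,\mathbf Z_\ell)$, where $P$ acts trivially on $W_g$. The group $P$ is the semidirect product of $\mathrm{GL}(r,\mathbf Z_\ell)$ and the unipotent radical. Let $H\subset\mathrm{Sp}(2g,\mathbf Z_\ell)$ be the image of $\operatorname{Aut}(B,\eta)$.

Theta series do not separate the cusps in one $P$-orbit. The next lemma says that they separate everything else.

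**Lemma 4.** *Suppose that $\chi_\xi(f|\gamma)=\chi_{\xi'}(f)$ for all $f\in\mathcal R_\infty$. Then $(B,\eta)\cong(B',\eta')$. If $\xi=\xi'$, then $\gamma\in PH$.*

*Proof.* Take $L=E_8$. The function $a\mapsto\chi_\xi(\theta_L[a])$ vanishes outside $V\otimes Y_g+L\otimes W$. On $V\otimes Y_g$ it is the value at $\xi$ of the theta constant of degree $g$ belonging to the image of $a$ in $V\otimes W_g$.

Suppose that it also vanishes outside $V\otimes Y+L\otimes W$ for a direct summand $Y$. We pair the characteristics in (3) with $v$ and find $Y_g\otimes\mathbf Q_\ell\subset Y\otimes\mathbf Q_\ell+W$. Hence $Y_g\subset Y$. So the function determines $Y_g$.

By (2) the hypothesis now gives $g=g'$ and $Y_g\gamma=Y_g$. Write $\gamma=u\delta$ with $u\in P$ and $\delta\in\mathrm{Sp}(2g,\mathbf Z_\ell)$. If the level structure of $\xi$ is changed by $\delta$, then $\xi$ and $\xi'$ have the same theta constants of degree $g$. Both assertions follow from lemma 3.

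The main step is to approximate a form of level one at all these cusps simultaneously.

**Lemma 5.** *For $F\in M_k$ and any $\xi$ and $j$ there is an $f\in\mathcal R_\infty$ with $\mathrm{ev}(f|\gamma)=\mathrm{ev}(F)$ for all $\gamma\in PH$.*

*Proof.* An element $\delta\in H$ induces an automorphism $\delta^*$ of $\mathcal F_j(\xi)$, and $\mathrm{ev}(f|\delta)=\delta^*\mathrm{ev}(f)$. As $F|\delta=F$, it is enough to treat $\gamma\in P$.

Let $J$ be a lattice of rank at most $r$, and let $c$ be an $O$-valued function on $(J/\ell J)^r$. A tuple $x\in J^r$ defines a map $B_j^r\to B_j\otimes J$ which pulls $\mathcal L_J$ back to $\mathcal L_{T(x)}$. We call a section $s\in H^0(B_j\otimes J,\mathcal L_J)$ *attainable* if there is an $f\in\mathcal R_\infty$ such that
$$\mathrm{ev}(f|\gamma)=\sum_{x\in J^r}c(xA^{-1})\,x^*s\;q^{T(x)}\tag5$$
for all $\gamma\in P$. Here $A$ is the component of $\gamma$ in $\mathrm{GL}(r,\mathbf Z_\ell)$, and the sum is truncated as before. We claim that every section is attainable.

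Embed $J$ primitively in a unimodular lattice $L$ ([N], 1.12.4). For $J=0$ we take $L=E_8$. Let $a$ be a characteristic of degree $g$ orthogonal to $J$. Choose $N$ so large that $Na$ is integral, and that every $x\in J^r+NL^r$ with $\operatorname{tr}T(x)\le j$ lies in $J^r$. Regard $c$ as a function on $(J/NJ)^r$ and extend it by zero to $(L/NL)^r$. The series
$$f=\sum_{x\in L^r}c(x)\,\theta_L[a](\tau,xz)\,q^{T(x)},\qquad(xz)_i=\sum_hz_{ih}x_h,$$
belongs to $\mathcal R_\infty$. On the support of $c$ the inner products of the $x_h$ with the components of $a$ are $\ell$-adic integers. By the formulas after (1), $f$ is therefore invariant under the unipotent radical of $P$, and $A$ acts by replacing $c(x)$ with $c(xA^{-1})$. So (5) holds with $s=s_a$.

The attainable sections form an $O$-module. For $J=0$ and $c=1$ they form a ring, which is all of $S_j$ by lemma 3. Multiplying by the corresponding series, we see that the attainable sections for any $J$ and $c$ form an $S_j$-module. The claim now follows from lemma 2.

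The group $\operatorname{Aut}(J)$ acts faithfully on $J/\ell J$, because $\ell\ge3$. So it acts freely on the $r$-tuples which generate $J/\ell J$. Let $c$ be the characteristic function of a system of representatives for the orbits. Then $c(xA^{-1})$ is again such a function. If $s$ is invariant under $\operatorname{Aut}(J)$, the right side of (5) is therefore independent of $A$. It equals
$$\Pi(J,s)=\sum_xx^*s\;q^{T(x)},$$
where $x$ runs over the $\operatorname{Aut}(J)$-orbits of tuples in $J^r$ which generate $J/\ell J$.

Consider a Fourier–Jacobi series with even integral exponents which is invariant under $\mathrm{GL}(r,\mathbf Z)$. It has a component $s_{J'}\in H^0(\mathcal L_{J'})^{\operatorname{Aut}(J')}$ for each lattice $J'$ of rank at most $r$. The component is characterized by the rule that $q^{T(x)}$ has the coefficient $x^*s_{J'}$ whenever $x$ generates $J'$. The expansion of $F$ is such a series, and so is $\Pi(J,s)$. The component of $\Pi(J,s)$ at $J$ is $s$. Its other nonzero components belong to proper sublattices of finite index in $J$, and these have larger determinant.

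Only finitely many lattices are generated by a tuple with $\operatorname{tr}T(x)\le j$. We go through them in order of increasing determinant, and subtract from the expansion of $F$ the series $\Pi(J,s)$ which removes the current component at $J$. This expresses $\mathrm{ev}(F)$ as a finite sum of series $\Pi(J,s)$, and completes the proof of lemma 5.

We put $\mathcal R=\mathcal R_\infty\cap\mathcal M_\ell$.

**Lemma 6.** *Let $\xi_1,\dots,\xi_t$ be test objects over $\kappa$ of dimension at most $n$, with the $(B_i,\eta_i)$ pairwise non-isomorphic. For $F\in M_k$ and any $j$ there is an $f\in\mathcal R$ with $\mathrm{ev}_{\xi_i,j}(f|\gamma)=\mathrm{ev}_{\xi_i,j}(F)$ for all $i$ and all $\gamma\in K$.*

*Proof.* Each $f\in\mathcal R_\infty$ defines a locally constant function $(\gamma,i)\mapsto\mathrm{ev}_{\xi_i,j}(f|\gamma)$ on the compact space $\Omega=K\times\{1,\dots,t\}$. Let $E$ be the ring of these functions, and $\bar E$ the $\kappa$-algebra of their residues. Call two points of $\Omega$ equivalent if $\bar E$ does not separate them.

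By lemma 4 the class of $(\gamma,i)$ lies in $\gamma P_iH_i\times\{i\}$. We apply lemma 5 and translate by $\gamma^{-1}$. This gives a function in $E$ which has the required values on this class, and hence on an open neighbourhood $\Omega'$ of it.

For each point outside $\Omega'$, interpolation gives an idempotent of $\bar E$ which is 1 on the class and 0 at the point. By compactness a finite product of these idempotents is supported in $\Omega'$. The kernel of $E\to\bar E$ is a nil ideal, so this product lifts to an idempotent of $E$. The lift is the characteristic function of the same set.

Finitely many such sets cover $\Omega$. They yield a partition of unity in $E$, and so an $f\in\mathcal R_\infty$ with the required values everywhere. Finally we average $f$ over the principal congruence subgroup of level $\ell$ in $K$. This is possible because it is a pro-$\ell$ group. The average lies in $\mathcal R$ and has the same values.

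## Minkowski's number is a denominator.

**Theorem 7.** *For all sufficiently large $k$ we have*
$$\prod_{i=1}^n(\ell^{2i}-1)\cdot M_k\subset\Theta_k\otimes\mathbf Z_{(p)}.$$

*Proof.* Let $y$ be a closed point of $\operatorname{Spec}(\mathcal M_\ell/p)$ other than the vertex, given by $(\xi,\gamma)$. By (3) there is an $f\in\mathcal R_\infty$ of weight 4 with $\chi_\xi(f|\gamma)\ne0$. The elementary symmetric functions of its conjugates under the congruence subgroup of level $\ell$ lie in $\mathcal R$, and they do not all vanish at $y$. Since $\operatorname{Proj}\mathcal M_\ell$ is proper over $O$, the elements of $\mathcal R$ of positive weight have no common zero on it. Hence $\mathcal R$ is a finitely generated $O$-algebra and $\mathcal M_\ell$ is a finite $\mathcal R$-module.

Let $C$ be the graded $\mathcal R$-submodule of $\mathcal M_\ell/\mathcal R$ generated by all the $M_k$. Let $\mathfrak z$ be a maximal ideal of $\mathcal R$ which contains $p$ and is not the vertex. The finitely many points $y$ above $\mathfrak z$ are given by pairs $(\xi_i,\gamma)$. We may assume that the $(B_i,\eta_i)$ are pairwise non-isomorphic, since a change of level structure can be absorbed in $\gamma$.

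By lemma 6 and (4), any $F\in M_k$ is congruent to an element of $\mathcal R$ modulo an arbitrarily high power of $\bigcap_y\mathfrak m_y$. So $F\in\mathcal R+\mathfrak z^i\mathcal M_\ell$ for all $i$. Krull's intersection theorem gives $C_{\mathfrak z}=0$. The support of $C$ in $\operatorname{Proj}\mathcal R$ is closed and misses the special fibre, so it is empty. Therefore $M_k\subset\mathcal R$ for large $k$.

For such $k$ we write $F\in M_k$ as a sum of series $\theta(\psi)$. Choose $N$ so that all these $\psi$ are invariant under the congruence subgroup of level $N$. We sum $F|\gamma$ over $\mathrm{Sp}(2n,\mathbf Z/N)$. By (1) and lemma 1,
$$\#\mathrm{Sp}(2n,\mathbf Z/N)\cdot F\in O\Theta_k.$$
The order of this group is $\prod(\ell^{2i}-1)$ times a power of $\ell$. As $O$ is faithfully flat over $\mathbf Z_{(p)}$, theorem 7 follows.

**Theorem 8.** *There is a number $k_0$, depending only on $n$, such that $\nu_nM_k\subset\Theta_k$ for all $k\ge k_0$ divisible by 4.*

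*Proof.* For odd $p$ we take for $\ell$ an odd prime which is a primitive root modulo $p^2$, and we put $t=\lfloor2n/(p-1)\rfloor$. The $p$-part of $\prod(\ell^{2i}-1)$ is then that of $p^t\,t!$. For $p=2$ we take $\ell=3$, and the 2-part is that of $8^n\,n!$. In both cases this is the $p$-part of $\nu_n$. So the inclusion holds at each prime $p$ for $k\ge k_0(p)$.

It remains to make the bound independent of $p$. We already know that $\Theta_k$ has finite index in $M_k$ for all $k\ge k_1$, with some $k_1>0$. The ring $\bigoplus M_k$ is finitely generated over $\mathbf Z$ ([FC], V.2.3), say in weights at most $d$. Every monomial of weight at least $k_1$ is a product of monomials with weights between $k_1$ and $2k_1+d$. Suppose that $p$ divides none of the indices in this finite range. As $\bigoplus\Theta_k$ is a ring, $p$ then divides none of the indices for $k\ge k_1$. Only finitely many primes are left, and the theorem is proved.

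## No smaller denominator is possible.

For odd $p$ let $B$ be the Jacobian over $\mathbf Z_p$ of the curve $y^2=x^p-x$, and put $g=(p-1)/2$ and $q=p$. For $p=2$ let $B$ be the elliptic curve $y^2+y=x^3$ over $\mathbf Z_2$, and put $g=1$ and $q=8$. Fix a generator $\eta$ of $\omega_B^4$.

**Lemma 9.** *For every unimodular lattice $L\ne0$ we have $\theta_L(B,\eta)\in q\mathbf Z_p$.*

*Proof.* For $p=2$ we write $\theta_L$ as an integral polynomial in $E_4$ and $\Delta$. Borcherds proved that the coefficient of the pure power of $\Delta$ is divisible by 24 ([Bor]; see [Ho], theorem 5.10). This suffices because $E_4(B)=0$.

Let $p$ be odd, and choose an odd prime $\ell$ which is a non-residue modulo $p$. We work over $\kappa$. The map $x\mapsto x+1$ induces an automorphism $\sigma$ of $B$ with $1+\sigma+\dots+\sigma^{p-1}=0$. It acts freely on the nonzero points of $B[\ell]$. It fixes $\eta$, since $\kappa$ has no nontrivial $p$-th root of unity.

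Let $L'$ be the $\ell$-neighbour of $L$ defined by a vector $v\notin\ell L$ with $\ell^2\mid Q(v)$. Summing the defining series first over $w''$ gives
$$\theta_{L'}=\ell^{-g}\sum_{w\in W_g/\ell W_g}\theta_L[\ell^{-1}v\otimes w].$$
At $(B,\eta)$ the terms are constant on the orbits of $\sigma$. So in characteristic $p$ only $w=0$ contributes, and we get $\theta_{L'}(B)=\ell^{-g}\theta_L(B)=-\theta_L(B)$.

The neighbours of $E_8$ are isomorphic to $E_8$. Hence $\theta_{E_8}(B)=0$ in $\kappa$. By Kneser's theorem (see [CL], chapter 3), every $L$ is joined to a power of $E_8$ by a chain of $\ell$-neighbours. So $\theta_L(B)=0$ in $\kappa$, which is the assertion.

**Theorem 10.** *There is a positive integer $d$ such that the finite group $M_k/\Theta_k$ has exponent exactly $\nu_n$ for all multiples $k\ge k_0$ of $d$.*

*Proof.* Let $p\le2n+1$ and put $t=\lfloor n/g\rfloor$. For $0\le i\le t$ we define $\lambda_i:M_k\to\mathbf Z_p$ as follows. We apply Siegel's $\Phi$-operator until the degree is $ig$, and then evaluate at $(B^i,\eta^{\otimes i})$. Then $\lambda_i(\theta_L)=\theta_L(B,\eta)^i$. Put
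$$\sum a_iX^i=X(X-q)\cdots(X-(t-1)q),\qquad\lambda=\sum a_i\lambda_i.$$
Binomial coefficients are integral on $\mathbf Z_p$. So lemma 9 gives $\lambda(\Theta_k)\subset q^t\,t!\,\mathbf Z_p=\nu_n\mathbf Z_p$.

On the other hand $\lambda\equiv\lambda_t$ modulo $p$. Some power $\omega^d$, with $4\mid d$, is generated by its sections on the minimal compactification over $\mathbf Z$ ([FC], V.2). For $d\mid k$ there is therefore an $F\in M_k$ such that $\lambda_t(F)$ is a unit. The order of $F$ modulo $\Theta_k$ is divisible by the $p$-part of $\nu_n$. Together with theorem 8 this gives the exponent.

The primes dividing $\nu_n$ are those with $p\le2n+1$. So we obtain:

**Corollary 11.** *The theta series span $M_k/pM_k$ for all large $k$ divisible by 4 if and only if $p>2n+1$.*

There is also a consequence for congruences between automorphic forms. Let $X$ be the set of classes of unimodular lattices of rank $2k$, where $k\ge k_0$, and let $p>\max(2k,2n)+1$. Then the form on $I=\mathbf Z_p[X]$ which makes the classes $[L]$ orthogonal of norm $\#\operatorname{Aut}(L)$ is unimodular. Let $I_0$ be the kernel of $[L]\mapsto\theta_L$. Its orthogonal complement $I_1$ consists of the theta lifts from degree $n$.

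**Corollary 12.** *The congruence module $I/(I_0\oplus I_1)$ is isomorphic to the cokernel of the map $\operatorname{Hom}(M_k,\mathbf Z_p)\to M_k\otimes\mathbf Z_p$ defined by the tensor $\sum_L\theta_L\otimes\theta_L/\#\operatorname{Aut}(L)$.*

*Proof.* By theorem 8 we have $I/I_0=M_k\otimes\mathbf Z_p$. So the adjoint map identifies $\operatorname{Hom}(M_k,\mathbf Z_p)$ with $I_1$. The composite of the two maps is given by the tensor.

For $k>2n+1$, Siegel's formula identifies this tensor with the mass times a restriction of the Eisenstein series of degree $2n$. The pullback formula expresses it by values of standard $L$-functions at $k-n$. Zhang [Z] obtained an identity of this kind in degree 2 under Taylor–Wiles hypotheses.

## The linear relations between the theta series.

Let $p$ be any prime, and let $X$ be the set of classes of unimodular lattices of rank $m=2k$. We say that a lattice $M$ of rank $m$ has *type* $r$ if $M^\vee/M$ is a hyperbolic quadratic space of dimension $2r$ over $\mathbf F_p$. Its unimodular overlattices correspond to the maximal isotropic subspaces. These fall into two families, to which we give the signs $\epsilon=\pm1$. We put
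$$D(M)=\sum_{L\supset M}\epsilon(L)[L].$$
For $p=2$ and $r=k$ this is the combination of [BFW]. As observed there, an isotropic subspace which is not maximal lies in equally many members of each family. Hence
$$\sum_{L\supset M,\ x_1,\dots,x_n\in L}\epsilon(L)=0\qquad(n<r)\tag6$$
for any vectors $x_i$, and $D(M)$ is a relation between the theta series of degree $n<r$.

For the converse we use three results on a Hecke eigenform $\varphi$ on $X$.

* By Arthur and Taïbi ([A], [T], [CL]), $\varphi$ has a parameter $\bigoplus\pi_i[d_i]$ with $\sum n_id_i=m$. Here $\pi_i$ is a self-dual cuspidal representation of $\mathrm{PGL}(n_i)$ of level one, which is orthogonal if $d_i$ is odd. The Satake parameters of $\varphi$ at $p$ are the numbers $\alpha p^{(d_i-1)/2-t}$, where $0\le t<d_i$ and $\alpha$ is a Satake parameter of $\pi_i$. This classification assumes the twisted weighted fundamental lemma (see [Mü]), and so does theorem 13.
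* By [JS], $p^{-1/2}<|\alpha|<p^{1/2}$, and the Euler product of $L(s,\pi_i)$ converges absolutely for $\operatorname{Re}s>1$.
* Suppose that the standard $L$-function of $\varphi$ has a pole at a positive integer $t$, and no zero or pole at a larger integer. Then $\sum\varphi(L)\theta_L/\#\operatorname{Aut}(L)$ is nonzero in all degrees $\ge k-t$ ([Bö2], theorem 3.4).

**Theorem 13.** *If $m\ge3n+2$, then the $D(M)$ with $M$ of type $n+1$ span all linear relations over $\mathbf Q$ between the theta series of degree $n$ and rank $m$.*

*Proof.* Let $N_r$ be the space of complex functions on $X$ which vanish on all $D(M)$ of type $r$. By (6) and a count of dimensions, it suffices to show that $\varphi\mapsto\sum\varphi(L)\theta_L/\#\operatorname{Aut}(L)$ is injective on $N_{n+1}$.

If $M$ has type $r+1$, the sum of the $D(M')$ over its overlattices $M'$ of type $r$, with compatible signs, is a nonzero multiple of $D(M)$. So $N_r\subset N_{r+1}$. Consider the operator
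$$(E_r\varphi)(L)=\sum_{M\subset L\text{ of type }r}\epsilon(L)\sum_{L'\supset M}\epsilon(L')\varphi(L').$$
It satisfies $\langle E_r\varphi,\varphi\rangle=\sum_M|\varphi(D(M))|^2/\#\operatorname{Aut}(M)$, so its kernel is $N_r$. Let $T_i$ be the Hecke operator which sums over the $L'$ with $L/(L\cap L')\cong\mathbf F_p^i$. Then $E_r$ is $(-1)^rT_r$ plus a combination of the $T_i$ with $i<r$. Thus $N_r$ is stable under the Hecke algebra. So is the kernel of the theta map, and we need only consider eigenforms.

Let $x_1^{\pm1},\dots,x_k^{\pm1}$ be the Satake parameters at $p$, and put $f(t)=\prod(t-x_i-x_i^{-1})$. By the triangularity of the Satake transform, the eigenvalue of $E_r$ is $\lambda_r(f)$ for a linear form $\lambda_r$ on the polynomials of degree at most $k$. This form involves only the coefficients of $t^k,\dots,t^{k-r}$, and the last of them does occur. So the $\lambda_r$ are linearly independent.

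Let $U$ be an isotropic subspace of dimension $r-1$ of the $p$-adic quadratic space. By (6) and Möbius inversion, $E_r$ kills every function of a self-dual $\mathbf Z_p$-lattice $L$ which depends only on $L\cap U$. Among these functions are the spherical vectors induced from the stabilizer of $U$, with the trivial representation on the orthogonal factor. Their Satake parameters are $1,p,\dots,p^{k-r}$ together with $r-1$ arbitrary numbers. Hence $\lambda_r$ is a linear combination of the evaluations at $p^i+p^{-i}$ for $0\le i\le k-r$. The $k-n$ forms $\lambda_{n+1},\dots,\lambda_k$ therefore span the same space as the evaluations with $0\le i\le k-n-1$.

So an eigenform $\varphi\in N_{n+1}$ has the Satake parameter $p^{k-n-1}$. By the bound for $|\alpha|$, its Arthur parameter contains a term $\pi[d]$ with $d$ odd and $d\ge m-2n-1$. We take $d$ as large as possible. Our hypothesis gives $3d>m$, so $\pi$ has dimension at most 2. Representations of $\mathrm{PGL}(2)$ are symplectic, so $\pi$ is trivial. Every term with $n_i\ge2$ has $d_i\le(m-d)/2<d$.

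The standard $L$-function thus has a pole at $(d+1)/2$, and no zero or pole to the right of it. As $k-(d+1)/2\le n$, the theta series of $\varphi$ is nonzero in degree $n$. This completes the proof of theorem 13.

The role of the ratio $1/3$ is the same as in the work of Bergeron, Millson and Moeglin [BMM]. Theorems 8 and 13 together give generators and relations. For large $k$, the module $M_k\otimes\mathbf Z[1/\nu_n]$ is the largest torsion-free quotient of $\mathbf Z[1/\nu_n][X]$ in which the $D(M)$ of type $n+1$ vanish.

## Open problems.

1. How small can $k_0$ be? Some bound is needed, since the basis problem fails even over $\mathbf C$ in degree 14 and weight 16 [CL]. The normalized cusp form of [BFW] does obey our estimate. By theorem 6 of that paper its denominator divides $2^{28}\cdot3^{14}\cdot5^6\cdot7^3\cdot11\cdot13\cdot23$, which divides $\nu_{12}$.

2. What is the structure of the finite group $M_k/\Theta_k$? Lemma 9 suggests a description in terms of abelian varieties with an automorphism of order $p$ in characteristic $p$.

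3. Do the $D(M)$, taken for all primes, generate the relations over $\mathbf Z[1/\nu_n]$ when the weight is large?
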